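\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\git}{/\!\!/}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Proj}{Proj}

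\title[Integral cohomology of O'Grady's tenfold]{Integral cohomology of O'Grady's tenfold via quasi-elliptic K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the integral cohomology of a hyperk\"ahler manifold of OG10-type is torsion-free. The main case is the prime $2$, where the absence of a universal sheaf obstructs the usual decomposition of the diagonal. We treat it by reducing O'Grady's construction modulo $3$. On a quasi-elliptic K3 surface, the equations of the moduli space become linear in some of the variables, and the diagonal of the stable locus decomposes once $3$ is inverted. As an application, we show that the fourth integral cohomology group is generated by the products of classes of degree $2$ and by half of the second Chern class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

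\section{Introduction}

\subsection{Background and motivation}
Let $X$ be a compact hyperk\"ahler manifold. Its Betti numbers have been computed for all the known deformation types. Over the integers, two further problems arise.
\begin{itemize}
\item[(i)] Does $H^*(X,\Z)$ have \emph{torsion}?
\item[(ii)] Which classes \emph{generate} the groups $H^k(X,\Z)$?
\end{itemize}
Both must be addressed before studying an action of a finite group on $X$. For instance, the Smith theory of Boissi\`ere, Nieper-Wisskirchen and Sarti \cite{BNS} relies on the integral structure of $H^4$. The results of Menet \cite{Menet} on the quotient by a group of prime order $p$ assume that $H^*(X,\Z)$ has no $p$-torsion.

For manifolds of $K3^{[n]}$-type, Markman \cite{Mar07} proved that there is no torsion, and Qin and Wang \cite{QW} gave an integral basis. Kapfer and Menet \cite{KM} solved both problems for the generalized Kummer fourfold. Much less is known for the ten-dimensional example of O'Grady \cite{OG}. Its second cohomology lattice was found by Rapagnetta \cite{Rap}, and its Betti numbers by de Cataldo, Rapagnetta and Sacc\`a \cite{dCRS}. Recently, Fu, Huang and Li \cite[Appendix]{FHL} showed that it has no $p$-torsion when $p>10$.

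The difficulty lies at the prime $2$. Markman's proof writes the diagonal of a moduli space in terms of a universal sheaf. O'Grady's manifold resolves a moduli space whose Mukai vector is divisible by $2$, and there one only has a twisted universal sheaf. The method still works with rational coefficients \cite{Bulles,FFZ}, but it decomposes only an even multiple of the diagonal, which gives no information modulo $2$. In this paper we obtain a decomposition of a different origin. It comes from a reduction to characteristic $3$, and its only denominators are powers of $3$.

\subsection{The main results}
\subsubsection*{Torsion}
\begin{thm}\label{main}
Let $X$ be a hyperk\"ahler manifold of OG10-type. Then $H^*(X,\Z)$ is torsion-free and concentrated in even degrees.
\end{thm}
With \cite{dCRS} and Poincar\'e duality, this determines all the integral cohomology groups of $X$. In degrees $0,2,4,6,8,10$, they are free of ranks $1$, $24$, $300$, $2899$, $22150$, $126156$.

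\subsubsection*{Generators in degree four}
\begin{thm}\label{H4}
Let $X$ be a hyperk\"ahler manifold of OG10-type. The cup product embeds $\Sym^2H^2(X,\Z)$ in $H^4(X,\Z)$ with index $2$. The class $c_2(X)$ is divisible by $2$, and
$$H^4(X,\Z)=\Sym^2H^2(X,\Z)+\Z\,\frac{c_2(X)}{2}.$$
\end{thm}

\subsubsection*{Stable sheaves in characteristic three}
The geometric result behind Theorem \ref{main} is the following. Its hypotheses are made precise in Sections \ref{nota} and \ref{surface}.
\begin{thm}\label{char3}
Let $S$ be the K3 surface $y^2=x^3+g(t)$ over $\overline{\F}_3$, where $g$ is a general form of degree $12$, endowed with a generic polarization. Let $U$ be the moduli space of stable sheaves on $S$ of rank $2$ with $c_1=0$ and $c_2=4$. Then, for every variety $T$, the exterior product
$$\CH_*(U)\otimes \CH_*(T)\longrightarrow \CH_*(U\times T)$$
is surjective after inverting $3$.
\end{thm}
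Supersingular O'Grady varieties have been studied with rational coefficients in \cite{FLZ,FHL}. For our purpose it is essential that $2$ is not inverted.

\subsection{Organization of the paper}
Section \ref{kunneth} collects the formal properties of the surjectivity condition in Theorem \ref{char3}. In Section \ref{model}, we extend O'Grady's desingularization to mixed characteristic. Theorem \ref{char3} is proved in Section \ref{sheaves} and Theorem \ref{main} in Section \ref{proofmain}. Section \ref{appli} contains the proof of Theorem \ref{H4} and some consequences for group actions.

\subsection{Notation}\label{nota}
Let $S$ be a K3 surface over an algebraically closed field. A polarization $H$ is \emph{generic} if no divisor $D$ satisfies $D\cdot H=0$ and $-4\leq D^2<0$. Such polarizations exist because these walls are locally finite in the ample cone. We denote:
\begin{itemize}
\item[(i)] by $M$ the moduli space of Gieseker semistable sheaves of rank $2$ with $c_1=0$ and $c_2=4$;
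\item[(ii)] by $U\subset M$ the stable locus;
\item[(iii)] by $N$ the Hilbert scheme $S^{[2]}$, whose points are viewed as ideal sheaves.
\end{itemize}
For $H$ generic, the strictly semistable sheaves are the extensions of two ideals in $N$. The notation $H^*(Y,\F_\ell)$ refers to \'etale cohomology, which over $\C$ is singular cohomology.

\subsection{Main idea and sketch of the proof of Theorem \ref{main}}
\subsubsection{Reduction to the stable locus}
Kirwan's resolution $\widehat M$ of $M$ is the union of $U$ and two smooth divisors without odd cohomology. If an odd multiple of the diagonal of $U$ is a sum of products of cycles, then $\widehat M$ has no odd cohomology modulo $2$, hence no $2$-torsion. Since $\widehat M$ has good reduction, it is enough to find such a decomposition in characteristic $3$.

\subsubsection{The spectral equation}
On the surface $y^2=x^3+g$, a general sheaf corresponds to a form $a$ of degree $4$ and a traceless $2\times2$ matrix $\phi$ of forms of degree $6$, up to conjugation, such that
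$$-\det\phi=a^3+g.$$
In characteristic $3$ the cubes form a vector space, so $a$ can be eliminated. Write $\phi=\phi_0(t^3)+t\phi_1(t^3)+t^2\phi_2(t^3)$. Since $\det\phi_0(t^3)$ is also a cube, the remaining equations are \emph{linear} in $\phi_0$. The moduli space is therefore generically an affine bundle over the quotient of a representation of $\PGL_2$, up to a universal homeomorphism.

\subsubsection{Conclusion}
A birational description does not control cohomology, so we describe every remaining stratum of $U$. The property in Theorem \ref{char3} passes to open subsets and to unions of strata. Hence we never need to know how the strata are attached to each other.

\section{The K\"unneth property}\label{kunneth}

\subsection{Definition and basic operations}
In this section $k=\overline{\F}_3$. A \emph{stack} is a quotient of an algebraic space of finite type over $k$ by a linear algebraic group. We set $A_*(Y):=\CH_*(Y)\otimes\Z[1/3]$, with the Chow groups of \cite{EG}. An \emph{affine bundle} is a torsor under a vector bundle.

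\begin{defi}
A stack $Y$ is \emph{K\"unneth} if $A_*(Y)\otimes A_*(T)\to A_*(Y\times T)$ is surjective for every stack $T$. The classes in the image are called \emph{decomposable}.
\end{defi}
This is the Chow--K\"unneth generation property, with coefficients in $\Z[1/3]$. The next lemma is standard; compare \cite{TotBG} and \cite[Section 3]{CL}.

\begin{lemme}\label{formal}
\leavevmode
\begin{itemize}
\item[(i)] Open substacks and products of K\"unneth stacks are K\"unneth. So is a stack with a finite stratification by K\"unneth stacks.
\item[(ii)] Let $Y'\to Y$ be an affine bundle or a finite universal homeomorphism. Then $Y'$ is K\"unneth if and only if $Y$ is.
\item[(iii)] The projectivization of a vector bundle on a K\"unneth stack is K\"unneth. So is $B\Gm$.
\item[(iv)] Let $E$ be a vector bundle of rank $r>0$ on $Y$. If $E\smallsetminus0$ is K\"unneth, then so is $Y$.
\end{itemize}
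\end{lemme}
\begin{proof}
Statement (i) follows from the definition and the localization sequence. In (ii), the pull-back (resp.\ the push-forward) is an isomorphism on $A_*$, and remains one after taking the product with $T$. Statement (iii) follows from the projective bundle formula. For (iv), we use descending induction on $i$ in the exact sequence
$$A_{i+r}(Y\times T)\xrightarrow{\ c_r(E)\ }A_i(Y\times T)\longrightarrow A_{i+r}((E\smallsetminus0)\times T)\longrightarrow0.\qedhere$$
\end{proof}
We will use (i), (ii) and (iii) without further mention.

\subsection{Quotients by $\PGL_2$}
We set $G:=\PGL_2$ and $\g:=\mathfrak{sl}_2$. Let $q(e):=-\det e$, and let $\langle\ ,\ \rangle$ be the symmetric bilinear form with $\langle e,e\rangle=q(e)$. Then $G=\mathrm{SO}(\g,q)$. The planes of $\g$ on which $q$ is degenerate are the Borel subalgebras. On such a plane $q=\chi^2$, where $\chi$ is the eigenvalue on the invariant line of $k^2$.

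\begin{lemme}\label{planes}
Let $B$ be a vector space of dimension $2$. The group $G$ acts freely on the injective maps $e:B^\vee\to\g$. Set $\Gamma:=q\circ e\in\Sym^2B$.
\begin{itemize}
\item[(i)] The quotient of the locus where $\Gamma$ is non-degenerate is the space of non-degenerate $\Gamma$.
\item[(ii)] The quotient of the locus where $\Gamma$ is degenerate is $B\smallsetminus0$, via $w:=\chi\circ e$. There $\Gamma=w^2$.
\end{itemize}
\end{lemme}
\begin{proof}
An isometry between two non-degenerate planes extends to a unique element of $\mathrm{SO}(\g,q)$, which gives (i). The group $G$ is transitive on Borel subalgebras. The stabilizer of one of them acts on it faithfully, as the group of all linear automorphisms preserving $\chi$. This gives (ii).
\end{proof}

\begin{lemme}\label{quadric}
\leavevmode
\begin{itemize}
\item[(i)] The stack $BG$ is K\"unneth.
\item[(ii)] Let $L$ be a line bundle on a variety $Y$ and let $\omega\in H^0(L^2)$. Assume that $Y$, its double cover $Y'=\{w\in L\mid w^2=\omega\}$ and $Y_0=\{\omega=0\}$ are K\"unneth. Then so is
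$$\mathcal Y:=\big[\{e\in\g\otimes L\mid q(e)=\omega\}/G\big].$$
\end{itemize}
\end{lemme}
\begin{proof}
We first prove (ii) when $Y_0=\emptyset$. Consider the vector bundle $E=e^\perp\subset\g$ on $\mathcal Y$. The stack $E\smallsetminus0$ parametrizes orthogonal pairs $(e,e')$ of independent vectors. By Lemma \ref{planes}, the locus $q(e')\neq0$ is $Y\times\Gm$ and the locus $q(e')=0$ is $Y'$. We conclude by Lemma \ref{formal} (iv).

The stack $[(\g\smallsetminus0)/G]$ has two strata. The open one, where $q\neq0$, is of the previous kind with $Y=Y'=\Gm$. The closed one is $B\mathbb G_a$, over which a point is an affine bundle. Hence (i) follows from Lemma \ref{formal} (iv).

In general, the part of $\mathcal Y$ over $Y_0$ has two strata. The locus $e=0$ is $Y_0\times BG$. The locus $e\neq0$ is the classifying stack of the vector group $L^{-1}$ over $Y_0$. Both are K\"unneth.
\end{proof}

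\subsection{Surfaces and fine moduli spaces}
We call a smooth quasi-projective surface a \emph{Zariski surface} if a finite purely inseparable extension of its function field is rational. Rational surfaces are included.

\begin{lemme}\label{zariski}
If $Y$ is a Zariski surface, then $Y$ and $Y^{[2]}$ are K\"unneth.
\end{lemme}
\begin{proof}
We may assume that $Y$ is projective. There is a morphism from an iterated blow-up of $\Pj^2$ to $Y$ which is a finite universal homeomorphism away from finitely many points of $Y$. So $Y$ has strata $Y_i$, each receiving a finite universal homeomorphism from an open subset of some $\Af^n$. In particular $Y$ is K\"unneth.

The variety $Y^{[2]}$ is stratified by $\Pj(T_Y)$, the products $Y_i\times Y_j$ with $i<j$, and the spaces of unordered pairs of distinct points in one $Y_i$. Up to universal homeomorphism, the latter are open in $\Af^n\times\big((\Af^n\smallsetminus0)/\pm1\big)$. The second factor is open in the line bundle $\cO(-2)$ over $\Pj^{n-1}$.
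\end{proof}

The following lemma is due to Markman \cite[Lemma 4]{Mar02}. We include a proof because we need it in integral Chow groups, over any algebraically closed field.

\begin{lemme}\label{markman}
Let $V_{-1}\xrightarrow{u}V_0\xrightarrow{v}V_1$ be a complex of vector bundles on a smooth variety. Assume that the cokernels of $v$ and $u^\vee$ are line bundles on the same smooth subvariety $\Delta$, of even codimension $m\geq2$. Assume that $V:=V_0-V_{-1}-V_1$ has rank $m-2$. Then $c_m(V)=[\Delta]$.
\end{lemme}
\begin{proof}
Let $\beta$ be the blow-up of $\Delta$, with exceptional divisor $E$. The kernel of $\beta^*v$ and the saturation of the image of $\beta^*u$ are subbundles of $\beta^*V_0$. Their quotient $W$ is a vector bundle of rank $m-2$, and
$$[W]=\beta^*V+[L_1]-[L_2(E)],$$
where $L_1$ and $L_2$ are line bundles on $E$ pulled back from $\Delta$. We compute $\beta_*c(W)$ by Riemann--Roch without denominators. The fibres of $E\to\Delta$ have dimension $m-1$, so the terms involving $c_1(L_i)$ push forward to zero in degrees at most $m$. In these degrees,
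$$\beta_*c(W)=c(V)\cdot\beta_*\frac{1}{1-E^2}=c(V)\cdot(1-[\Delta]).$$
The result follows from $c_m(W)=0$.
\end{proof}

Let $Y$ be a fine moduli space of stable sheaves on a K3 surface, of dimension $m>0$. By stability and Serre duality, the lemma applies to a complex computing $R\Hom(F_1,F_2)[1]$ on $Y\times Y$, with $\Delta$ the diagonal (see \cite[Theorem 1]{Mar02}).

\begin{prop}\label{fine}
Let $S$ be a K\"unneth K3 surface over $k$. Every projective fine moduli space $Y$ of stable sheaves on $S$ is K\"unneth. In particular, all the $S^{[n]}$ are K\"unneth.
\end{prop}
\begin{proof}
We may assume that $\dim Y>0$. Filtering by the dimension of supports, we see that $K_0(S)\otimes K_0(Y)\to K_0(S\times Y)$ is surjective after inverting $3$. So a multiple $3^j[\mathcal F]$ of the universal sheaf is a sum of exterior products. The same then holds for $9^j[R\Hom(F_1,F_2)]$ on $Y\times Y$, whose total Chern class is therefore decomposable. Extracting a $9^j$-th root only requires denominators which are powers of $3$. By Lemma \ref{markman}, we get $[\Delta]=\sum a_i\times b_i$ in $A_*(Y\times Y)$. Every $z\in A_*(Y\times T)$ is then equal to $\sum b_i\times\mathrm{pr}_{T*}(a_i\cdot z)$.
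\end{proof}

\section{O'Grady's construction in mixed characteristic}\label{model}

\subsection{Reminders on O'Grady's manifold}\label{reminders}
Let $S$ be a complex K3 surface with a generic polarization. We recall the following facts from \cite[Sections 1 and 2]{OG}; see also \cite[Section 4]{FFZ}.
\begin{itemize}
\item[(i)] Kirwan's procedure gives, after two blow-ups, a smooth projective variety $\widehat M\to M$. The complement of $U$ in $\widehat M$ is the union of two smooth divisors $\widehat\Omega$ and $\widehat\Sigma$.
\item[(ii)] The divisor $\widehat\Omega$ is the bundle $\Pj(\Sym^2\mathcal A)$ over the Lagrangian Grassmannian bundle $\LG(T_N)\to N$, where $\mathcal A$ is the tautological bundle. The divisor $\widehat\Sigma$ is a $\Pj^1$-bundle over $N^{[2]}$.
\item[(iii)] Contracting $\widehat\Omega$ onto $\LG(T_N)$ gives a hyperk\"ahler manifold $\widetilde M$. Its deformations are the manifolds of \emph{OG10-type}.
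\end{itemize}
If a compact complex manifold has torsion-free cohomology, then so does its Hilbert square \cite[Theorem 2.2]{TotHilb}. Hence the cohomology of $N$ and of $N^{[2]}$ is torsion-free and concentrated in even degrees. The Leray spectral sequence gives, for every prime $\ell$,
\begin{equation}\label{boundary}
H^{\odd}(\widehat\Omega,\F_\ell)=H^{\odd}(\widehat\Sigma,\F_\ell)=0.
\end{equation}

\subsection{A smooth model}
\begin{prop}\label{smoothmodel}
Let $R$ be a complete discrete valuation ring of characteristic $0$, whose residue field is algebraically closed of odd characteristic. Let $\mathcal S$ be a polarized K3 surface over $R$, and assume that the polarization is generic on the special fibre. Then there is a smooth projective $R$-scheme $\widehat{\mathcal M}$ with two divisors smooth over $R$, such that:
\begin{itemize}
\item[(i)] the geometric generic fibre is $(\widehat M,\widehat\Omega,\widehat\Sigma)$;
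\item[(ii)] in the special fibre, the complement of the divisors is the moduli space of stable sheaves.
\end{itemize}
\end{prop}

The proof follows O'Grady's. We check that it requires neither complete reducibility nor \'etale slices. The polarization is also generic on the geometric generic fibre, since specialization embeds the Picard lattices.

\begin{proof}
By \cite{Langer}, the relative moduli space is a projective quotient $Q\git\bG$. Here $Q$ is open in a Quot scheme, $\bG=\PGL_n$, and $Q\to Q\git\bG$ is affine.

\smallskip
\noindent\emph{Step 1: semistable blow-ups.}
Let $Y$ be a $\bG$-scheme of finite type over $R$ which is affine over its quotient, and let $\mathcal J$ be an invariant ideal. In the blow-up of $\mathcal J$, let $Y'$ be the union of the affine open sets $D_+(h)$. Here $h$ runs over the invariant sections of $\mathcal J^j$, $j>0$, defined over affine open subsets of $Y\git\bG$. We call $Y'$ the \emph{semistable blow-up}. It is affine over $Y'\git\bG=\Proj\bigoplus(\mathcal J^j)^{\bG}$, which is projective over $Y\git\bG$ by Seshadri's finite generation theorem \cite{Ses}. The definition implies the following.
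\begin{itemize}
\item[(a)] Nothing changes outside the image of the centre in $Y\git\bG$.
\item[(b)] A point outside the centre whose orbit closure meets the centre is not in $Y'$.
\item[(c)] A point of $Y'$ over a point $y$ of the centre is semistable, in the projectivized normal cone, for the stabilizer of $y$.
\end{itemize}
In characteristic $0$, this is Kirwan's construction.

We work below at closed points of the special fibre; the same computations hold on the geometric generic fibre. At a sheaf $F$, the completion of $Q$ is defined by $\dim\Ext^2(F,F)_0=\dim\End(F)-1$ equations in a formally smooth $R$-scheme with the same relative tangent space. Over the residue field, their quadratic part is the Yoneda square. In particular, $Q$ is smooth over $R$ at the simple sheaves.

\smallskip
\noindent\emph{Step 2: the first blow-up.}
Let $\Omega\subset Q$ be the closed locus of the sheaves $I\oplus I$. It is a $\bG/\PGL_2$-bundle over $\mathcal S^{[2]}$, so it is smooth over $R$. The relative tangent spaces of $Q$ have constant dimension along $\Omega$. Hence the three local equations of $Q$ lie in the square of the ideal of $\Omega$.

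Set $E:=\Ext^1(I,I)$, with its symplectic form $\omega$. The normal space to $\Omega$ is $E\otimes\g\simeq E^3$. The leading terms of the equations are the components of
$$(v_1,v_2,v_3)\longmapsto\big(\omega(v_1,v_2),\ \omega(v_1,v_3),\ \omega(v_2,v_3)\big).$$
Their zero locus has codimension $3$, so it is the normal cone. Its non-zero elements are tensors $\psi$ of rank $1$ or $2$. At a tensor of rank $2$, the three equations have independent differentials. At a tensor $v\otimes x$, two of them have independent differentials. On the zero locus of these two, the third has a quadratic part of rank $4$, which is non-degenerate on $(v^\perp/v)\otimes(\g/x)$.

Let $Q_1$ be the semistable blow-up of $\Omega$. By (b) and (c), its points are of four kinds:
\begin{itemize}
\item[---] simple sheaves;
\item[---] points $[\psi]$ with $\psi$ of rank $2$;
\item[---] sheaves $I_1\oplus I_2$ with $I_1\neq I_2$;
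\item[---] points $[v\otimes x]$ with $q(x)\neq0$.
\end{itemize}
At points of the first two kinds, $Q_1$ and its exceptional divisor are smooth over $R$.

\smallskip
\noindent\emph{Step 3: the second blow-up.}
Let $\Sigma\subset Q_1$ be the reduced closure of the points of the third kind. It contains those of the fourth kind: the arc $I_t\oplus I_0$, where $I_t$ has tangent vector $v$, tends to $[v\otimes\mathrm{diag}(1,-1)]$.

At $I_1\oplus I_2$ there is one equation. Its quadratic part is the Serre pairing between the planes $\Ext^1(I_1,I_2)$ and $\Ext^1(I_2,I_1)$, so it also has rank $4$. By the Morse lemma with parameters, the completed local ring of $Q_1$ at any point of $\Sigma$ is
$$R[[y_1,\dots,y_4,z]]/\big(y_1y_2+y_3y_4+h(z)\big),$$
with $7+\dim\bG$ parameters $z$. At a point of the fourth kind, one of the parameters can be taken to define the exceptional divisor. The scheme $\Sigma$ lies in the non-smooth locus, hence in $\{y=h=0\}$. But $\Sigma$ is flat over $R$ of relative dimension $7+\dim\bG$. Therefore $h=0$ and $\Sigma=\{y=0\}$.

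It follows that the semistable blow-up $Q_2$ of $\Sigma$ is smooth over $R$. Its two exceptional divisors $\Omega_2$ and $\Sigma_2$ are smooth over $R$ and meet transversally. By (a) and (b), their complement consists exactly of the stable sheaves.

\smallskip
\noindent\emph{Step 4: the stabilizers.}
A point $[\psi]$ of $\Omega_2\smallsetminus\Sigma_2$ spans a plane in $\g$. If this plane were a Borel subalgebra, the orbit closure of $[\psi]$ in $Q_1$ would meet $\Sigma$, contrary to (b). So the plane is non-degenerate. The stabilizer is the group $\mu_2$ acting on it by $\pm1$, and it acts non-trivially on the normal line to $\Omega_2$.

At a point of $\Sigma$, the stabilizer is the torus fixing a non-isotropic $x\in\g$ (third kind) or its normalizer (fourth kind). The normal cone consists of the tensors $a\otimes y$, with $y\in x^\perp$ and $a$ in a plane with trivial action. In the second case it is twisted by the dual of the line spanned by $x$. By (c), the points of $\Sigma_2$ satisfy $q(y)\neq0$. On $\Sigma_2\smallsetminus\Omega_2$, the stabilizer is thus $\mu_2$, and it acts non-trivially on the normal line. On $\Sigma_2\cap\Omega_2$, it is the group $\mu_2\times\mu_2$ preserving the lines spanned by $x$ and $y$, on which it acts by characters $\chi_x$ and $\chi_y$. It acts on the two normal lines by the independent characters $\chi_x$ and $\chi_x\chi_y$.

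\smallskip
\noindent\emph{Step 5: conclusion.}
The stack $[Q_2/\bG]$ is a smooth tame Deligne--Mumford stack over $R$. Its coarse space is $\widehat{\mathcal M}:=Q_2\git\bG$ by \cite[Theorem 8.3.2]{Alper}. The stabilizers have constant order along each of the three boundary strata, so they act trivially on the tangent spaces of these strata. In suitable local coordinates, they are therefore generated by the sign changes of the equations of $\Omega_2$ and $\Sigma_2$. Hence $\widehat{\mathcal M}$ and the images of the two divisors are smooth over $R$. Statement (i) holds because the construction commutes with flat base change. Statement (ii) holds because $\bG$ acts freely on the stable locus.
\end{proof}

\section{Stable sheaves on a quasi-elliptic K3 surface}\label{sheaves}

\subsection{Notation and hypotheses}\label{surface}
In this section $k=\overline{\F}_3$. Let $k[t]_n$ be the space of forms of degree $n$ in $t_1,t_2$. We set
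$$s_i:=t_i^3,\qquad\tau_1:=t_1t_2^2,\qquad\tau_2:=t_1^2t_2,$$
so that $\tau_1^2=s_2\tau_2$, $\tau_2^2=s_1\tau_1$ and $\tau_1\tau_2=s_1s_2$. A form $h$ of degree $3n$ has a unique expression
\begin{equation}\label{cubes}
h=h_0+\tau_1h_1+\tau_2h_2,\qquad h_0\in k[s]_n,\quad h_1,h_2\in k[s]_{n-1}.
\end{equation}
It is a cube if and only if $h_1=h_2=0$. For $g\in k[t]_{12}$ we set $g':=t_2g_1-t_1g_2\in k[t]_{10}$, which is the derivative of $g$ in the chart $t_2=1$. We fix $g$ such that:
\begin{itemize}
\item[(G1)] $g'$ has ten simple zeros;
\item[(G2)] $g+a^3$ is not a square, for any $a\in k[t]_4$.
\end{itemize}
Condition (G1) is open, and it holds for $t_1^{10}t_2^2+t_1^2t_2^{10}$. Condition (G2) excludes a set of dimension at most $12$ in a space of dimension $13$. So a general $g$ satisfies both. By (G1), the forms $g_1$ and $g_2$ have no common zero.

The Weierstrass surface $y^2=x^3+g$ has ten singular points, all of type $A_2$. Its minimal resolution $S$ is a K3 surface. It has a fibration $p:S\to\Pj^1$, with fibre class $f$ and a section $\sigma$, and $R^1p_*\cO_S=\cO(-2)$. Ten fibres consist of three concurrent smooth rational curves, and the others are cuspidal cubics. We denote by $\mathcal C$ the set formed by $\sigma$ and the thirty components of the reducible fibres.

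Adjoining a cube root of $t_1/t_2$ turns $g$ into a cube, so $S$ is a Zariski surface. By Lemma \ref{zariski}, Proposition \ref{fine} applies to $S$.

We fix a generic polarization and stratify $U$. Strata carry their reduced structure, and we describe them on geometric points. Each description uses only cohomology groups of constant dimension along the stratum, so it works in families. It is unchanged when a family is twisted by a line bundle from the base, so it gives an isomorphism on the stratum of $U$.

\subsection{The spectral equation}
The key statement is the following. Let
$$Z:=\{(a,\phi)\in k[t]_4\times(\g\otimes k[t]_6)\mid q(\phi)=a^3+g\}.$$

\begin{prop}\label{key}
The stack $[Z/G]$ is K\"unneth.
\end{prop}
\begin{proof}
Forgetting $a$ is a finite universal homeomorphism from $Z$ onto the variety $Z'$ of all $\phi$ such that $q(\phi)-g$ is a cube. Write $\phi=\phi_0+\tau_1\phi_1+\tau_2\phi_2$ as in (\ref{cubes}). The equations of $Z'$ are
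\begin{equation}\label{linear}
2\langle\phi_0,\phi_1\rangle=g_1-s_1\,q(\phi_2),\qquad 2\langle\phi_0,\phi_2\rangle=g_2-s_2\,q(\phi_1).
\end{equation}
They are linear in $\phi_0$. We first determine when they can be solved.

\smallskip
\noindent\emph{Step 1: the solvability condition.}
Consider the quadric $\Xi=\Pj^1_s\times\Pj^1_\lambda\subset\Pj^3$ and the line bundle $L:=\cO(1,-1)$. We set
$$\psi:=\lambda_2\phi_1-\lambda_1\phi_2,\qquad c:=s_1\lambda_2^3-s_2\lambda_1^3,\qquad d:=\lambda_2g_1-\lambda_1g_2.$$
Thus $\psi\in\g\otimes H^0(\cO(1,1))$ consists of three linear forms on $\Pj^3$. They cut out a linear space $\Pi$, and we put $W:=\Pi\cap\Xi$. On $W$ we have $(\phi_1,\phi_2)=(\lambda_1e,\lambda_2e)$ for a unique $e\in\g\otimes H^0(W,L)$.

For a point of $Z'$, the scheme $W$ contains no line $\{s\}\times\Pj^1$. Otherwise $g_1$ and $g_2$ would both vanish at $s$, by (\ref{linear}). We restrict from now on to the $\psi$ with this property. The map of vector bundles on $\Pj^1_s$
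$$\g\otimes\cO(2)\longrightarrow\cO(3)^{\oplus2},\qquad\xi\longmapsto(\langle\xi,\phi_1\rangle,\langle\xi,\phi_2\rangle)$$
then vanishes nowhere. Its cokernel is the direct image of $\cO_W(3,1)$, via $(r_1,r_2)\mapsto\lambda_2r_1-\lambda_1r_2$. Its kernel is either a line bundle of non-negative degree, or a subbundle of $\cO(2)^{\oplus3}$ of rank $2$ and degree at least $3$. In both cases the kernel has no $H^1$. So (\ref{linear}) has a solution exactly when its right-hand side vanishes in the cokernel, that is, when
\begin{equation}\label{solvable}
c\,q(e)=d\quad\text{on }W.
\end{equation}
Where $h^0(\cO_W(3,1))$ is constant, $Z'$ is an affine bundle over the set of $\psi$ satisfying (\ref{solvable}). It remains to show that the quotients of these sets by $G$ are K\"unneth.

\smallskip
\noindent\emph{Step 2: two auxiliary surfaces.}
The curve $c=0$ is parametrized by $s=(\lambda_1^3:\lambda_2^3)$, and $d$ restricts to $g'(\lambda)$ on it. By (G1), it meets the smooth rational curve $d=0$ transversally at ten points. Hence
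$$Y_1:=\{\omega\in L^2\mid c\,\omega=d\}$$
is a smooth rational surface. Its double cover
$$Y_2:=\{w\in L\mid c\,w^2=d\}$$
is branched along the smooth curve $\{\omega=0\}\simeq\{d=0\}\simeq\Pj^1$, so it is smooth. In affine coordinates, its equation is $w^2(s-\lambda^3)=g_1-\lambda g_2$. Put $s=t^3$, $z=t-\lambda$ and $\eta=wz$. The equation becomes $(\eta^2-g_2)z=g'$, which can be solved for $z$. Therefore $Y_2$ is a Zariski surface. By Lemma \ref{zariski}, the varieties $Y_i$ and $Y_i^{[2]}$ are K\"unneth.

\smallskip
\noindent\emph{Step 3: the strata.}
For a point of $Z'$, the space $\Pi$ cannot be a plane. Indeed, we would have $\phi=\phi_0+h\,\xi$, with $\xi\in\g$ constant and $h=\tau_1h_1+\tau_2h_2$. Modulo cubes, $g$ would be equal to $2h\langle\phi_0,\xi\rangle+h^2q(\xi)$. If $q(\xi)\neq0$, completing the square contradicts (G2). If $q(\xi)=0$, then $\langle\phi_0,\xi\rangle$ divides both $g_1$ and $g_2$. So $\Pi$ is a point or a line, and four cases remain.

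\emph{(1) $W$ is empty.} There is no condition, and $\psi$ varies in an open subset of a representation of $G$. We apply Lemma \ref{quadric} (i).

\emph{(2) $W=\Pi$ is a point of $\Xi$.} On the $\psi$ vanishing at a given point, the linear map $\psi\mapsto e$ is surjective. By (\ref{solvable}), the stratum is open in an affine bundle over $\{(\omega,e)\mid\omega\in Y_1,\ q(e)=\omega\}$. We apply Lemma \ref{quadric} (ii), with $Y=Y_1$, $Y'=Y_2$ and $Y_0=\Pj^1$.

\emph{(3) $\Pi$ is a line not contained in $\Xi$.} Then $W$ has length $2$ and embeds in $\Pj^1_s$. Set $B:=H^0(W,L)$. The map $\psi\mapsto e$ identifies the $\psi$ having this zero scheme with the injective maps $e:B^\vee\to\g$. Moreover, $q(e)$ is the image of $\Gamma=q\circ e$ under the surjection $\Sym^2B\to H^0(W,L^2)$. We use Lemma \ref{planes}. Where $\Gamma$ is non-degenerate, the quotient by $G$ is open in an affine line bundle over
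$$\{(W,\omega)\mid\omega\in H^0(W,L^2),\ c\,\omega=d\},$$
which is an open subset of $Y_1^{[2]}$. Where $\Gamma$ is degenerate, the quotient is open in
$$\{(W,w)\mid w\in H^0(W,L),\ c\,w^2=d\},$$
which is an open subset of $Y_2^{[2]}$.

\emph{(4) $W=\Pi=\Pj^1\times\{\lambda\}$.} By (\ref{solvable}), this line passes through one of the ten points $c=d=0$. Here $e$ is an injective map $B^\vee\to\g$ with $B=H^0(\cO_{\Pj^1}(1))$, and $\Gamma=d/c$ is prescribed. By Lemma \ref{planes}, the quotient by $G$ is a finite set.
\end{proof}

\subsection{Sheaves which are not locally free}
\begin{lemme}\label{notfree}
The closed subset of $U$ formed by the sheaves which are not locally free is K\"unneth.
\end{lemme}
\begin{proof}
Let $F$ be such a sheaf and $E:=F^{\vee\vee}$. We have $\chi(E)=4-c_2(E)>0$ and $E\simeq E^\vee$, so $E$ has a section. By slope semistability, it gives a sequence $0\to\cO\to E\to I_W\to0$ with $W$ finite. By stability, $F\cap\cO$ has colength at least $3$ in $\cO$, so $W$ has length at most $1$. Then $\Ext^1(I_W,\cO)=H^1(I_W)^\vee=0$, and $E$ is trivial. We obtain
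$$0\longrightarrow F\longrightarrow V\otimes\cO\longrightarrow T\longrightarrow0,\qquad V=\Hom(F,\cO)^\vee,$$
with $T$ of length $4$. By stability, every non-zero $v\in V$ generates a subsheaf of $T$ of length at least $3$.

We claim that $T$ is cyclic. Suppose that $T_x$ is not, and let $\mathfrak m$ be the maximal ideal at $x$. Then no $v$ generates $T_x$. At any other point of the support, some non-zero $v$ would also fail to generate. So $T=T_x$, and $\mathfrak mv=\mathfrak mT$ has length $2$ for all $v\neq0$. The bilinear map
$$\beta:\mathfrak m/\mathfrak m^2\times V\longrightarrow\mathfrak mT/\mathfrak m^2T$$
is thus surjective for each fixed $v\neq0$. Its target cannot have dimension $2$, since $\det\beta(\cdot,v)$ would vanish for some $v\neq0$. So $\beta$ is a perfect pairing and $\mathfrak m^2T$ has length $1$. Multiplication from $\mathfrak mT/\mathfrak m^2T$ to $\mathfrak m^2T$ is then given by a non-zero linear form $\nu$ on $\mathfrak m/\mathfrak m^2$. Commutativity gives $\nu(\xi)\beta(\xi',v)=\nu(\xi')\beta(\xi,v)$. Hence $\beta$ vanishes on $\ker\nu$, a contradiction.

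So $T$ is a line bundle on some $\zeta\in S^{[4]}$. The sheaf $F$ amounts to $\zeta$ together with a map $\zeta\to\Pj^1$, up to $\PGL_2$. Stability forces this map to be an embedding.

We parametrize these embeddings by the classical pencil of conics (compare \cite{CE}). Let $B_\zeta$ be the kernel of the trace $H^0(\omega_\zeta)\to k$. For $\zeta\subset\Pj^1$, adjunction identifies $H^0(\omega_{\Pj^1}(\zeta))$ with $B_\zeta$. So $B_\zeta$ embeds $\zeta$ in a plane, and $\Pj^1$ becomes a smooth conic containing $\zeta$. Conversely, such a conic gives an embedding of $\zeta$ in $\Pj^1$. The two constructions are inverse, because the only units of $\cO_\zeta$ preserving $B_\zeta$ are the scalars. Our stratum is therefore open in the projectivization of the rank $2$ vector bundle $\ker\big(\Sym^2B_\zeta\to H^0(\omega_\zeta^{2})\big)$, over an open subset of $S^{[4]}$.
\end{proof}

\subsection{Bundles which jump on a rational curve}
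\begin{lemme}\label{jump}
The subset of $U$ formed by the vector bundles which are non-trivial on some curve of $\mathcal C$ is K\"unneth.
\end{lemme}
\begin{proof}
We order $\mathcal C$ and stratify by the first curve $C$ on which $F$ is non-trivial, and by the integer $j\geq1$ such that $F|_C\simeq\cO(j)\oplus\cO(-j)$. There is a sequence
$$0\longrightarrow F'\longrightarrow F\longrightarrow\cO_C(-j)\longrightarrow0,$$
unique up to a scalar, where $F'$ is a vector bundle with $c_1(F')=-C$. The bundle $F'|_C$ is an extension of $\cO(j)$ by $\cO(2-j)$. So the groups
$$\Ext^i(\cO_C(-j),F')=H^{i-1}(C,F'|_C(j-2))$$
vanish for $i\neq1$. Conversely, any locally free extension has the prescribed splitting type on $C$. Hence the stratum is open in a vector bundle over a stack $\mathfrak B$, which is a finite type open substack of the stack of rank $2$ bundles with the Chern classes of $F'$. The scalar automorphisms of $F$ disappear because the quotient $\cO_C(-j)$ is fixed.

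It remains to see that $\mathfrak B$ is K\"unneth. Choose a polarization lying on no wall for these Chern classes, and consider the Harder--Narasimhan stratification of $\mathfrak B$. Some curve has intersection number $1$ with $C$. So slope semistability implies slope stability, and the moduli space $Y$ is projective and fine. The stable stratum is open in $Y\times B\Gm$, which is K\"unneth by Proposition \ref{fine}.

An unstable stratum is open in the stack of extensions
$$0\to L_1\to F'\to L_2\otimes I_\zeta\to0,\qquad\zeta\in S^{[n]},$$
where $L_1$ and $L_2$ are fixed line bundles with $\deg L_1>\deg L_2$. By Serre duality $\Ext^2(L_2\otimes I_\zeta,L_1)=0$. So this stack is a quotient $[E_1/E_0]$ of two vector bundles over $S^{[n]}\times B\Gm^2$. It is K\"unneth, since $E_1\to[E_1/E_0]$ is an affine bundle.
\end{proof}

\subsection{Bundles with sections along the fibres}
Let $U'\subset U$ be the open set of vector bundles which are trivial on all the curves of $\mathcal C$, and let $F\in U'$. We have $H^0(F)=0$ by stability, $F\simeq F^\vee$ and $\chi(F)=0$. Hence $H^*(F)=0$. By the Leray spectral sequence, the direct images of $F$ have no cohomology, so
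\begin{equation}\label{direct}
p_*F\simeq R^1p_*F\simeq\cO(-1)^{\oplus r}
\end{equation}
for some $r$. Since $R^1p_*F$ is locally free, $H^0(F(f))$ restricts isomorphically to the space of sections over each fibre. On a reducible fibre, a section vanishing at one point vanishes everywhere, because $F$ is trivial on the components. It follows that $r\leq2$. We denote the three strata of $U'$ by $U_r$.

\begin{lemme}\label{U1}
The stratum $U_1$ is K\"unneth.
\end{lemme}
\begin{proof}
The section of $F(f)$ is non-zero on every fibre, and it has no zero on the reducible ones. So its zero scheme $\zeta$ is finite, of length $4$, and we get
$$0\longrightarrow\cO\longrightarrow F(f)\longrightarrow I_\zeta(2f)\longrightarrow0.$$
The condition $r=1$ means that $H^0(I_\zeta(2f))=0$. On this open subset of $S^{[4]}$, the spaces $\Ext^1(I_\zeta(2f),\cO)$ form a vector bundle of rank $2$. The stratum $U_1$ is open in its projectivization.
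\end{proof}

\begin{lemme}\label{U2}
The stratum $U_2$ is K\"unneth.
\end{lemme}
\begin{proof}
Let $V:=H^0(F(f))$. The map $V\otimes\cO\to F(f)$ is an isomorphism along the reducible fibres. Its determinant cuts out $p^{-1}(D)$, for a divisor $D\subset\Pj^1$ of degree $2$. Dualizing gives
$$0\longrightarrow F^\vee(-f)\longrightarrow V^\vee\otimes\cO\longrightarrow T\longrightarrow0,$$
where $T$ is a pure sheaf on $p^{-1}(D)$. We push this sequence forward and use (\ref{direct}). Since $p_*T$ is torsion, it is the cokernel of $\cO(-2)^{\oplus2}\to V^\vee\otimes\cO$. It has length $4$, so $p_*T=V^\vee\otimes\cO_D$. The following map $\cO(-2)^{\oplus2}\to V^\vee\otimes\cO(-2)$ is injective, hence bijective. So $R^1p_*T=0$.

We claim that $T$ is a flat family over $D$ of torsion-free sheaves of rank $1$ and degree $2$. This is clear if $D$ is reduced. Otherwise let $\epsilon$ be a local parameter, and consider the surjection $T/\epsilon T\to\epsilon T$. The sheaf $\epsilon T$ is pure and non-zero, so both sides have rank $1$ on the fibre. Moreover $H^0(\epsilon T)=\epsilon V^\vee$ and $H^1(\epsilon T)=0$, so both sides have Euler characteristic $2$. The surjection is therefore an isomorphism, which proves the claim.

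Let $S^\circ\subset S$ be the union of the irreducible fibres. It is its own compactified Jacobian of degree $2$, with universal sheaf $I_\Delta(3\sigma)$; see \cite[Section 8]{AK}. The sections of this sheaf along the fibres form a vector bundle $\mathcal W$ of rank $2$ on $S^\circ$. The family $T$ gives a subscheme $W\subset S^\circ$ mapping isomorphically onto $D$. The bundle $F$ then amounts to $W$ and a trivialization of $\Pj(\mathcal W|_W)$, up to $\PGL_2$. Conversely, such data define a point of $U_2$ under open conditions.

If $W=\{x_1,x_2\}$, the second datum is an isomorphism $\Pj(\mathcal W_{x_1})\simeq\Pj(\mathcal W_{x_2})$, that is, a non-degenerate point of $\Pj(\mathcal W_{x_1}\otimes\mathcal W_{x_2})$. These tensor products form a vector bundle on the space of unordered pairs, which is open in $S^{[2]}$. If $W$ is non-reduced, the second datum is a connection on $\Pj(\mathcal W)$ along a tangent direction. These connections form an affine bundle over an open subset of $\Pj(T_S)$. Both parts are K\"unneth.
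\end{proof}

\subsection{The open stratum}
We use the spectral construction (compare \cite{FMW}).

\begin{lemme}\label{U0}
The stratum $U_0$ is isomorphic to an open substack of $[Z_{\mathrm{red}}/G]$.
\end{lemme}
\begin{proof}
Let $F\in U_0$, $E:=F(\sigma+2f)$ and $V:=H^0(E)$. Since $Rp_*F=0$, restriction to $\sigma$ gives $Rp_*E\simeq E|_\sigma\simeq V\otimes\cO$. So $H^1(E)=H^2(E)=0$, and the evaluation $V\otimes\cO\to E$ is an isomorphism along $\sigma$.

Let $C_0+C_1+C_2$ be a reducible fibre, where $C_0$ meets $\sigma$. The evaluation is also an isomorphism along $C_1\cup C_2$. Otherwise a non-zero $v\in V$ would vanish on $C_1\cup C_2$, since $E$ is trivial on both curves. It would then have a double zero on $C_0$, where $E\simeq\cO(1)^{\oplus2}$. So it would vanish on $C_0$, and in particular at a point of $\sigma$.

We obtain an exact sequence
\begin{equation}\label{spectral}
0\longrightarrow V\otimes\cO\longrightarrow E\longrightarrow\mathcal G\longrightarrow0.
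\end{equation}
Here $\mathcal G$ is a sheaf on a member of $|2\sigma+4f|$ which avoids $\sigma$ and the exceptional curves over the Weierstrass model. This member has equation $x=a$, with $a\in k[t]_4$. Pushing (\ref{spectral}) forward gives $p_*\mathcal G=V\otimes\cO(-2)$. Multiplication by $y$ is then a matrix $\phi\in\End(V)\otimes k[t]_6$ with $\phi^2=a^3+g$. By (G2) it is not scalar, so it is traceless and $(a,\phi)\in Z$. The vanishing of $H^1(E)$ and $H^2(E)$ says that (\ref{spectral}) is the universal extension of $\mathcal G$ by $\cO$.

Conversely, let $(a,\phi)\in Z$ be such that the curve $x=a$ avoids the ten singular points. It defines a sheaf $\mathcal G$ on $S$ with $H^0(\mathcal G)=0$ and $h^1(\mathcal G)=2$. Let $E$ be its universal extension. The condition $E(-\sigma-2f)\in U_0$ is open, and where it holds the two constructions are inverse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char3}]
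The stratum $U_0$ is K\"unneth by Lemma \ref{U0} and Proposition \ref{key}. The other strata are K\"unneth by Lemmas \ref{notfree}, \ref{jump}, \ref{U1} and \ref{U2}.
\end{proof}

\section{Integral cohomology of O'Grady's tenfold}\label{proofmain}

\subsection{A vanishing criterion}
\begin{lemme}\label{criterion}
Let $Y$ be a smooth projective variety over an algebraically closed field in which the prime $\ell$ is invertible. Let $D_1$ and $D_2$ be smooth divisors with $H^{\odd}(D_i,\F_\ell)=0$, and let $Y^\circ$ be their complement. Let $\gamma\in\CH^{\dim Y}(Y\times Y)$ be a class such that:
\begin{itemize}
\item[(i)] $\gamma$ acts as zero on $H^{\odd}(Y,\F_\ell)$;
\item[(ii)] $\gamma$ restricts to $n[\Delta]$ on $Y^\circ\times Y^\circ$, with $n$ prime to $\ell$.
\end{itemize}
Then $H^{\odd}(Y,\F_\ell)=0$.
\end{lemme}
\begin{proof}
By localization, $n[\Delta]-\gamma$ is a sum of cycles coming from the $D_i\times Y$ and the $Y\times D_i$. The action of each of them on odd cohomology factors through some $H^{\odd}(D_i,\F_\ell)$. So multiplication by $n$ is zero on $H^{\odd}(Y,\F_\ell)$.
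\end{proof}

\subsection{The prime $2$}
Let $S$ be the surface of Section \ref{surface}, with a generic polarization. By Deligne \cite{Del}, the polarized surface lifts to a complete discrete valuation ring $R$ which is finite over the Witt vectors of $k$. We embed $R$ in $\C$ and denote by $\widehat M$ the complex variety associated with this lift.

\begin{prop}\label{two}
We have $H^{\odd}(\widehat M,\F_\ell)=0$ for every prime $\ell\neq3$.
\end{prop}
\begin{proof}
Let $Y$ be the special fibre of the model given by Proposition \ref{smoothmodel}. By (\ref{boundary}) and smooth proper base change, its two boundary divisors have no odd cohomology with coefficients in $\F_\ell$. Their complement is $U$. By Theorem \ref{char3}, we can write $3^j[\Delta]=\sum a_i\times b_i$ in $\CH^{10}(U\times U)$. Taking closures gives a sum of products of algebraic cycles on $Y\times Y$, which acts as zero on odd cohomology. Lemma \ref{criterion} gives $H^{\odd}(Y,\F_\ell)=0$, and we conclude by smooth proper base change.
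\end{proof}

\subsection{The prime $3$}
For the remaining prime we may invert $2$. It is then enough to follow the denominators in the argument of \cite{Mar07,Bulles,FFZ}.

\begin{prop}\label{three}
We have $H^{\odd}(\widehat M,\F_3)=0$.
\end{prop}
\begin{proof}
We work over $\C$. For $m\gg0$, the spaces $\Pj(H^0(F(m)))$ form an \'etale locally trivial $\Pj^r$-bundle $P\to U$. The product $P\times S$ carries a family $\mathcal F$ which restricts to $\cO(1)\boxtimes F$ over each fibre \cite[Section 3]{Mar02}. Choose a smooth projective compactification $\overline P$ with a morphism $\pi:\overline P\to\widehat M$, and extend $\mathcal F$ to a class in $K_0(\overline P\times S)$. For a point $x\in S$, the class $\eta:=c_1(\mathcal F|_{\overline P\times x})$ is twice the hyperplane class on the fibres of $P\to U$.

Let $\theta:=c_{10}(-R\Hom(\mathcal F_1,\mathcal F_2))\in\CH^{10}(\overline P\times\overline P)$. By Lemma \ref{markman}, it restricts to $[P\times_UP]$ on $P\times P$. Therefore
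$$\gamma:=(\pi\times\pi)_*\big(\theta\cdot(\eta^r\times\eta^r)\big)$$
restricts to $4^r[\Delta]$ on $U\times U$. The topological K-theory of $S$ is free and concentrated in degree $0$. By the K\"unneth theorem, the topological classes of $\mathcal F$ and of $R\Hom(\mathcal F_1,\mathcal F_2)$ are sums of exterior products. So the integral cohomology class of $\gamma$ is a sum of products of classes of even degrees. It acts as zero on odd cohomology, and Lemma \ref{criterion} applies.
\end{proof}

\subsection{Main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{two} and \ref{three}, we have $H^{\odd}(\widehat M,\F_\ell)=0$ for every prime $\ell$. Any $\ell$-torsion in $H^i(\widehat M,\Z)$ would contribute to both $H^{i-1}(\widehat M,\F_\ell)$ and $H^i(\widehat M,\F_\ell)$. So $H^*(\widehat M,\Z)$ is torsion-free and concentrated in even degrees. The morphism $\widehat M\to\widetilde M$ has degree $1$, hence $H^*(\widetilde M,\Z)$ is a direct summand of $H^*(\widehat M,\Z)$. Finally, every manifold of OG10-type is diffeomorphic to $\widetilde M$.
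\end{proof}

\section{Applications}\label{appli}

\subsection{The fourth cohomology group}
We take $X=\widetilde M$ over $\C$, and denote by $\widetilde\Sigma$ the image of $\widehat\Sigma$. Let $\delta\in H^2(N,\Z)$ be half the class of the exceptional divisor. We use the following known facts.
\begin{itemize}
\item[(a)] We have $H^2(X,\Z)=\Lambda\oplus\Z b$, where $\Lambda$ is the image of the Mukai map $\mu:H^2(N,\Z)\to H^2(X,\Z)$ and has rank $23$. The class $\mu(\alpha)$ comes from a class on $M$ which pulls back to $\alpha\otimes1+1\otimes\alpha$ on $N\times N$. The class $b$ has degree $1$ on the fibres of $\widehat\Sigma\to N^{[2]}$, and $[\widetilde\Sigma]\equiv\mu(\delta)$ modulo $2$. See \cite{Rap,Per}.
\item[(b)] The fibre $\LG$ of $X\to M$ over a point $I\oplus I$ is a quadric threefold. Near it, $X$ is isomorphic to $\C^4\times T^*\LG$; see \cite{LS}.
\item[(c)] In $H^*(N,\F_2)$, squaring is injective on $H^2$ and $c_2(N)=\delta^2$. This is read from the integral basis of $H^4(N,\Z)$; see \cite{QW} and \cite[Section 6]{BNS}.
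\end{itemize}

\begin{proof}[Proof of Theorem \ref{H4}]
Let $Y\to N^2\smallsetminus\Delta$ be the pull-back of the $\Pj^1$-bundle $\widehat\Sigma$. For every prime $\ell$ we have a restriction map
$$\rho:H^4(X,\F_\ell)\longrightarrow H^4(Y,\F_\ell)=H^4(N^2,\F_\ell)\oplus H^2(N^2,\F_\ell)\,b.$$
Set $J:=\Sym^2\Lambda\oplus\Lambda b$, which has rank $299$. The map $J\otimes\F_\ell\to H^4(Y,\F_\ell)$ is injective. This is clear on $\Lambda b$. On $\Sym^2\Lambda$, the K\"unneth component of type $(2,2)$ is the symmetrization map. It is injective for $\ell$ odd. For $\ell=2$ its kernel consists of the squares, which are detected by the component of type $(4,0)$ thanks to (c). Since $H^4(X,\Z)$ is free of rank $300$, it follows that $J$ embeds in it with quotient $\Z$.

Let $l\in H^4(\LG,\Z)$ be the class of a line, which is a generator. The fibres of $\widehat\Sigma$ specialize to lines in $\LG$, so $b$ restricts to the hyperplane class. Hence the restriction $H^4(X,\Z)\to\Z l$ kills $J$ and sends $b^2$ to $2l$. We show that it is surjective.

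Fix a point $x\in S$ outside the subscheme defined by $I$. The complexes $R\mathcal Hom(F,F)|_x$ define a perfect complex $\mathcal E$ on the stack $[Q_2/\bG]$ of Section \ref{model}. The class $c_2(\mathcal E)|_U$ is algebraic, so it extends to a class $\kappa\in H^4(X,\Z)$. Let $\mathcal L$ be the punctured normal bundle of the divisor $[(\Omega_2\smallsetminus\Sigma_2)/\bG]$, restricted to the fibre over $I\oplus I$. By the Gysin sequence, $\kappa$ and $c_2(\mathcal E)$ have the same pull-back to $\mathcal L$. By Step 4 of the proof of Proposition \ref{smoothmodel} and Lemma \ref{planes} (which holds over $\C$ as well), $\mathcal L\to\LG$ is the bundle of non-degenerate elements of $\Sym^2\mathcal A$. On it we have
$$\mathcal E=\cO\oplus\g=\cO\oplus\mathcal A^\vee\oplus\det\mathcal A,\qquad c_2(\mathcal E)=c_2(\mathcal A)-c_1(\mathcal A)^2=-l.$$
Pull-back to this $\GL_2/\mathrm O_2$-bundle is injective modulo $2$, because $H^*(B\mathrm O_2,\F_2)$ is free over $H^*(B\GL_2,\F_2)$. So $\kappa|_{\LG}$ is an odd multiple of $l$. Therefore $H^4(X,\Z)/J\to\Z l$ is an isomorphism, and $\Sym^2H^2(X,\Z)=J\oplus\Z b^2$ has index $2$.

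By (b), we have $c_2(X)|_{\LG}=2c_2(\LG)-c_1(\LG)^2=-2l$. So the reduction of $c_2(X)$ modulo $2$ lies in $J\otimes\F_2$. In K-theory, $T_X|_Y=T_{N^2}+\cO(\widetilde\Sigma)+\cO(-\widetilde\Sigma)$. By (a) and (c), we get modulo $2$
$$\rho(c_2(X))=c_2(N)\otimes1+1\otimes c_2(N)+(\delta\otimes1+1\otimes\delta)^2=0.$$
Hence $c_2(X)$ is divisible by $2$. Its half restricts to $-l$, so it generates $H^4(X,\Z)/J$.
\end{proof}

\subsection{Group actions and quotients}
By Theorem \ref{main}, the hypothesis of \cite{Menet} on the torsion of $H^*(X,\Z)$ holds for every manifold of OG10-type and every prime. We record three consequences.

\begin{cor}
Let $X$ be of OG10-type and let $\Gamma$ be a group of automorphisms of prime order $p$.
\begin{itemize}
\item[(i)] The torsion of $H^*(X/\Gamma,\Z)$ is killed by $p$.
\item[(ii)] We have $\dim H^*(X^\Gamma,\F_p)\leq176904$.
\item[(iii)] If $H^1(\Gamma,H^*(X,\Z))=0$, then the equivariant spectral sequences with coefficients in $\Z$ and $\F_p$ degenerate at the second page, and $H^{\odd}(X^\Gamma,\F_p)=0$.
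\end{itemize}
\end{cor}
\begin{proof}
A torsion class on $X/\Gamma$ pulls back to zero on $X$, so (i) follows from the transfer. Statement (ii) is Smith's inequality, since $\dim H^*(X,\F_p)=176904$. In (iii), the second page with coefficients in $\Z$ is concentrated in even total degrees, so the sequence degenerates. The remaining assertions then follow from \cite[Section 2.4]{Menet}.
\end{proof}

\end{document}
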